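# Dense rational points on Calabi–Yau manifolds of Picard number one

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

A standard conjecture, contained in Campana's conjecture on special varieties, says that a smooth projective variety over a number field with trivial canonical bundle is *potentially dense*: its rational points become Zariski dense over a finite extension. The usual constructions need an abelian fibration or an infinite automorphism group. A strict Calabi–Yau manifold of Picard number one has neither.

**Problem.** Is there a strict Calabi–Yau manifold over a number field, of geometric Picard number one, whose rational points are Zariski dense?

Here *strict* means simply connected, of dimension $N\ge3$, with no holomorphic $i$-forms for $0<i<N$.

**Previous results.**

- Potential density is known for K3 surfaces that are elliptic or have infinitely many automorphisms [BT], for certain Hilbert schemes of K3 surfaces [HT], and for certain abelian-fibred Calabi–Yau threefolds [BHPT]. All of these have Picard number at least two.
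- In Picard number one, Amerik and Voisin [AV] proved it for the varieties of lines of many cubic fourfolds. Amerik, Bogomolov and Rovinsky [ABR] gave a second proof. These varieties are hyper-Kähler fourfolds.
- For rational self-maps in general, [AC] gives dense orbits over uncountable fields when there is no invariant fibration. Over $\overline{\mathbb Q}$, [Am] gives infinite orbits, which need not be dense.

This account is from memory. I know of no earlier solution of the Problem in any dimension. We solve it in arbitrarily large dimension, and over $\mathbb Q$ itself.

Fix $r\ge2$ and put
$$m=r+1,\qquad V=\mathbb Q^{\binom{m+2}{2}},\qquad N=\frac{m(m^2+2)}3=11,\ 24,\ 45,\dots$$
Let $B$ be the affine space of cubic forms on $V$. For $f\in B$, let
$$X_f=\{E\in \mathrm{Gr}(m,V): f|_E=0\}$$
be the variety of $r$-planes in the cubic. Let $B^\circ$ be the dense open set where $X_f$ is smooth of dimension $N$. For $f\in B^\circ$, the variety $X_f$ is a strict Calabi–Yau manifold of geometric Picard number one ([Vo], [DM], [Ba, §1.1]). It carries Voisin's rational self-map $\Psi$. A point has *dense orbit* if all its forward iterates are defined and form a Zariski dense subset of $X_f$.

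**Theorem 1.** Let $r\geq2$ and let $K$ be a number field. For every $f\in B^\circ(K)$ outside a thin set, some point of $X_f(\overline K)$ has dense orbit. In particular, $X_f$ is potentially dense.

By Cohen's bound for thin sets [Se, §3.4], this covers 100% of integral cubics ordered by height. It also proves the Zariski dense orbit conjecture for these pairs $(X_f,\Psi)$.

**Theorem 2.** Let $r\geq2$ and let $E_*\subset V$ be a coordinate subspace of dimension $m$. There are a prime power $q$ and an integral cubic $f_*$ vanishing on $E_*$ with the following property. Every integral cubic $f\equiv f_*\pmod q$ vanishing on $E_*$ lies in $B^\circ$, and $E_*$ has dense orbit in $X_f$. In particular, **$X_f(\mathbb Q)$ is Zariski dense in $X_f$.**

I do not prove that the exceptional set in Theorem 1 is empty.

**Method.** Bai [Ba, §2] writes down cubics for which a coordinate plane is fixed by $\Psi$, computes $d\Psi$ there by a first-order deformation, and reads global information from the eigenvalues. He obtains, for general $f$,
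$$\Psi^*\omega=(-2)^m\omega\qquad(\omega\in H^0(X_f,K_{X_f})).\tag{1}$$
His eigenvalues are $1$ and $-2$, which satisfy too many multiplicative relations to force dense orbits. We apply his idea to a cycle of $2r+3$ coordinate planes and show that its eigenvalues have Galois group $S_N$. Together with (1), this excludes all multiplicative relations. The passage from independent eigenvalues to dense orbits by $p$-adic linearization is due to [ABR]. Theorem 2 needs a version that is uniform in $f$.

**Standard results used.** Besides (1) and Chebotarev's theorem, we use the following.

- **Uniform position** [ACGH, III.1]. In characteristic zero, the generic hyperplane section of an integral projective curve of degree $N$ has monodromy group $S_N$.
- **Hilbert irreducibility** [Se, Ch. 3]. An irreducible finite étale cover of a dense open subset of $\mathbb A^n_K$ has irreducible fibres over all $K$-points outside a thin set, and $K^n$ is not thin.
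- **Yu's estimate** [Yu]. If $\lambda_1,\dots,\lambda_N\in\mathbb C_p$ are multiplicatively independent algebraic numbers of absolute value $1$, there are $C,\tau\ge1$ with
$$|\lambda_1^{n_1}\cdots\lambda_N^{n_N}-1|_p\ge C^{-1}\|n\|^{-\tau}\qquad(0\ne n\in\mathbb Z^N).\tag{2}$$
Here $\|n\|$ is the archimedean maximum norm.
- **Kaplansky's theorem** [Ka]. A continuous function from a compact subset of a $p$-adic field to that field is a uniform limit of polynomials.

## 2. The Voisin map in families

Let $\mathcal X=\{(f,E):f|_E=0\}$. For $(f,E)\in\mathcal X$, consider
$$\gamma:V\to \mathrm{Sym}^2E^*,\qquad v\mapsto(\partial_vf)|_E.$$
If $\gamma$ is surjective, its kernel $F$ has dimension $m+1$ and contains $E$. Then $f|_F=\ell^2\ell'$, where $\ell$ is an equation of $E$ in $F$.

Let $\mathcal X^\circ$ be the open set where $\gamma$ is surjective and $\ell'\neq0$. The Voisin map is $\Psi(f,E)=(f,\ker\ell')$. The construction works in families and defines a morphism $\mathcal X^\circ\to\mathcal X$ over $\mathbb Q$.

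Surjectivity of $\gamma$ implies surjectivity of $\mathrm{Hom}(E,V/E)\to\mathrm{Sym}^3E^*$, the differential of the equations of $X_f$. Hence $\mathcal X^\circ\to B$ is smooth of relative dimension $N$, even over singular cubics.

Put
$$k=2m+1,\qquad h=\binom m2,$$
so that $\dim V=k+h$. Let $\mathcal X_k$ be the open set of points $x$ with $x,\Psi x,\dots,\Psi^{k-1}x\in\mathcal X^\circ$. The *multipliers* of a fixed point of $\Psi^k$ in $\mathcal X_k$ are the eigenvalues of $d\Psi^k$ on the tangent space to its fibre $X_f$.

## 3. A cycle of planes and its multipliers

In §§3–4 we work over $\mathbb C$. Choose a basis $e_j$ ($j\in\mathbb Z/k$), $e'_w$ ($1\le w\le h$) of $V$, with coordinates $x_j,y_w$. Let $\zeta$ be a primitive $k$-th root of unity. For parameters $a=(a_1,\dots,a_h)$, with $a_w=(a_{w1},\dots,a_{wm})\in\mathbb C^m$, set
$$f_a=\sum_{j\in\mathbb Z/k}x_jx_{j+m}^2+\sum_{w=1}^h\sum_{\delta=1}^m\sum_{j\in\mathbb Z/k}a_{w\delta}\,\zeta^{wj}\,y_wx_jx_{j+\delta}.$$
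This cubic is invariant under
$$\sigma:\quad e_j\mapsto e_{j+1},\qquad e'_w\mapsto\zeta^{-w}e'_w.$$
Put $E_i=\langle e_i,\dots,e_{i+m-1}\rangle$ and $F_i=\langle e_i,\dots,e_{i+m}\rangle$. Since $k=2m+1$,
$$f_a|_{F_i}=x_ix_{i+m}^2.\tag{3}$$

Define linear forms in auxiliary variables $u_1,\dots,u_h$ by
$$U(\delta,j)=\sum_w a_{w\delta}\zeta^{wj}u_w.$$
Let $\Delta(a)$ be the determinant of the $h$ forms $U(\delta,j)$ with $1\le\delta\le m-1$ and $0\le j\le m-1-\delta$.

**Lemma 3.** If $\Delta(a)\ne0$, then $(f_a,E_i)\in\mathcal X^\circ$ and $\Psi(E_i)=E_{i+1}$ for all $i$.

*Proof.* By symmetry take $i=0$. For $0\le j<m$ we have $\gamma(e_{j-m})=x_j^2$. The quadrics $\gamma(e'_w)$ are combinations of the $h$ squarefree monomials on $E_0$, with determinant $\pm\Delta(a)$. So $\gamma$ is surjective, and (3) gives the rest. ∎

For $1\le c<d\le m$, put
$$L_{cd}=z^dU(c,-d)+z^cU(d,-c)+U(d-c,c)$$
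and
$$R_{cd}=\begin{cases}L_{cd}&d<m,\\ zL_{cm}-2U(c+1,0)&d=m,\ c\le m-2,\\ z^2L_{m-1,m}-2zU(m,0)+4U(1,0)&(c,d)=(m-1,m).\end{cases}\tag{4}$$
These are $h$ linear forms in $u$. Let $P(z;a)$ be their determinant. Column $w$ of the matrix is linear in $a_w$ and involves no other parameters. Thus **$P$ is linear in each vector $a_w$.**

**Lemma 4.** If $\Delta(a)\ne0$, $z\ne0$ and $P(z;a)=0$, then $z^k$ is a multiplier of $(f_a,E_0)$.

*Proof.* Choose $u\ne0$ annihilated by all the $R_{cd}$. Put
$$\phi=\sum_jb_je_j+\sum_wu_we'_w,$$
with the $b_j$ to be chosen. Over $\mathbb C[\varepsilon]/(\varepsilon^2)$, set $\tilde e_i=e_i+\varepsilon z^i\sigma^i\phi$ for $i\in\mathbb Z$.

The restriction of $\partial_\phi f_a$ to $\{y=0\}$ is
$$Q(x)=\sum_jb_{j-m}x_j^2+2\sum_jb_{j+m}x_jx_{j+m}+\sum_{\delta,j}U(\delta,j)x_jx_{j+\delta}.$$
With $x=\sum_{i=0}^mt_ie_i$, invariance under $\sigma$ gives
$$f_a\Big(\sum_{i=0}^mt_i\tilde e_i\Big)=t_0t_m^2+\varepsilon\sum_{i=0}^m z^it_i\,Q(\sigma^{-i}x).$$
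In the $\varepsilon$-term, raising all indices of a monomial by one, within $[0,m]$, multiplies its coefficient by $z$. So it suffices to consider monomials with least index $0$. Apart from $t_0t_m^2$, they are listed below, where $[d=m]$ is $1$ if $d=m$ and $0$ otherwise.

| Monomial | Coefficient |
|---|---|
| $t_0^3$ | $b_{-m}$ |
| $t_0t_d^2$, $0<d<m$ | $b_{d-m}+z^dU(d,-d)$ |
| $t_0^2t_d$, $0<d\le m$ | $z^db_{m+1-d}+U(d,0)+2[d=m]\,b_m$ |
| $t_0t_ct_d$, $0<c<d\le m$ | $L_{cd}+2[d=m]\,z^cb_{m-c}$ |

Take $b_0=0$, and choose $b_{-m},\dots,b_{-1}$ so that the first two lines vanish. The third line vanishes if
$$b_{m+1-d}=-z^{-d}U(d,0)\quad(d<m),\qquad b_1=-z^{-m}\big(U(m,0)-2z^{-1}U(1,0)\big).$$
The fourth line then equals $R_{cd}$ divided by a power of $z$, so it vanishes too.

Thus $f_a$ restricts on $\langle\tilde e_0,\dots,\tilde e_m\rangle$ to a unit times $t_0t_m^2$. Therefore $\langle\tilde e_0,\dots,\tilde e_{m-1}\rangle$ defines a tangent vector $\xi$ to $X_{f_a}$ at $E_0$, and its image under $\Psi$ is $\langle\tilde e_1,\dots,\tilde e_m\rangle$. That is,
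$$d\Psi(\xi)=z\,d\sigma(\xi).$$
We have $\xi\ne0$ because $u\ne0$. Since $\sigma$ commutes with $\Psi$ and $\sigma^k=1$, we get $d\Psi^k(\xi)=z^k\xi$. ∎

## 4. The Galois group

Let $\mathcal L\subset\mathbb C[z]$ be the linear span of all the polynomials $P(z;a)$.

**Lemma 5.**

1. $\Delta$ is a nonzero irreducible polynomial.
2. $P$ has degree $N$ in $z$. Its leading coefficient is a root of unity times $\Delta$, and $P(0;a)=\pm2^m\Delta$.
3. $\mathcal L$ contains $z^e$ and $z^{e+m}$ for some $e\geq 0$.
4. For suitable fixed $a_2,\dots,a_h$, three choices of $a_1$ give polynomials of degrees $N$, $N-1$ and $N-m$.

*Proof.* A *colouring* of $\{1,\dots,h\}$ by the colours $1,\dots,m$ specifies a value of $a$: put $a_{w\delta}=1$ if $w$ has colour $\delta$, and $0$ otherwise. Then $U(\delta,j)$ involves only the $u_w$ of colour $\delta$.

We repeatedly use the following Vandermonde fact. If $I$ lies in a set of $m$ consecutive integers and $J$ consists of $|I|$ consecutive integers, then $(\zeta^{wj})_{w\in I,j\in J}$ is invertible.

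**(1)** Give an arbitrary index $w_0$ the colour $m-1$. Cut the other indices, in increasing order, into runs of sizes $m-1,\dots,2$, coloured $1,\dots,m-2$. The matrix defining $\Delta$ becomes block diagonal with invertible blocks. Hence $\Delta\neq0$, and every variable $a_{w_0,m-1}$ occurs in $\Delta$.

The variables $a_{1,m-1},\dots,a_{h,m-1}$ appear in a single row, so $\Delta$ is homogeneous of degree one in them. In any factorization they therefore all occur in the same factor. That factor has degree one in every $a_w$, so the other factor is constant.

**(2)** The rows in (4) have degrees $d$, $m+1$ and $m+2$ respectively. These sum to $\sum_{d=2}^md(d-1)+m=N$.

The leading coefficients are the forms $U(c,-d)$. After multiplying column $w$ by $\zeta^{wm}$, they are the rows defining $\Delta$. The constant terms are also the rows defining $\Delta$, with $m-2$ of them multiplied by $-2$ and one by $4$.

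**(3)** For each $d=2,\dots,m$, give colour $d$ to an interval $I_d$ of size $d-1$. The rows $R_{cd}$ involve only colours at most $d$, so the matrix is block triangular.

For $d<m$, the diagonal block is $(z^c\zeta^{-wc})$, with $1\le c<d$ and $w\in I_d$. For $d=m$, its rows are $z^{c+1}\zeta^{-wc}$ for $c\le m-2$, together with $z^{m+1}\zeta^{-w(m-1)}-2z$. Therefore
$$P=\kappa\, z^e\Big(z^m-2(-1)^m\prod_{w\in I_m}\zeta^w\Big),$$
where $\kappa\ne0$ and $e$ depends only on $m$.

Since $m\ge3$, we may take either $I_m=\{1,\dots,m-1\}$, or $I_2=\{1\}$ and $I_m=\{2,\dots,m\}$. The two products differ by the factor $\zeta^{m-1}\ne1$. This proves (3).

**(4)** Take the colouring in (1) with $w_0=1$. It gives degree $N$. Now recolour the index $1$. Every row other than $R_{m-1,m}$ keeps its degree and has leading coefficient $U(c,-d)$, with $c\le m-2$.

If $1$ receives colour $m$, then $R_{m-1,m}$ has degree $m+1$ and leading coefficient $U(m,1-m)$. The matrix of leading coefficients is block diagonal and invertible, so $\deg P=N-1$.

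If $1$ receives colour $1$, then $R_{m-1,m}=z^2U(1,m-1)+4U(1,0)$. The colour-$1$ block of leading coefficients is $(\zeta^{wj})$, with $1\le w\le m$ and $j\in\{-m,\dots,-2\}\cup\{m-1\}$. These $j$ are distinct modulo $k$, so this block is an invertible Vandermonde matrix. The blocks of colours $2,\dots,m-2$ are unchanged, so $\deg P=N-m$. ∎

**Proposition 6.** The Galois group $G$ of $P$ over $\mathbb C(a)$ is $S_N$.

*Proof.* **Step 1: $P$ is irreducible in $\mathbb C[z,a]$.** In a factorization, both factors are homogeneous in $a$. Since $\Delta$ is irreducible, one factor has constant leading coefficient in $z$, and hence lies in $\mathbb C[z]$. It divides $z^e$ by Lemma 5(3). It does not vanish at $0$ by Lemma 5(2). So it is constant.

**Step 2: ratios of elements of $\mathcal L$ generate $\mathbb C(z)$.** The field they generate contains $z^m$, so it equals $\mathbb C(z^d)$ for some $d\mid m$. By Lemma 5(4), it contains a function with a simple pole at infinity. Thus $d=1$.

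**Step 3: $G$ is primitive.** View $G$ as the monodromy group over the open set $A^\circ$ of parameters where $P$ has $N$ distinct roots. Suppose it preserves a partition into blocks of size $b$, with $1<b<N$. For $a\in A^\circ$, let $\Pi(a)\subset\mathbb C[z]_{\le b}$ be the span of the monic polynomials whose root sets are the blocks. Then $\dim\Pi(a)\ge2$.

Fix $w$, and move $a_w$ along a line $a_w+sv$, keeping the other vectors fixed. On this line $P=P_0+sP_1$. As polynomials in $(z,a,v)$, the two polynomials $P_0,P_1$ are irreducible and not proportional. For general $(a,v)$ they are therefore coprime of degree $N$ in $z$.

The root sets along such a line are the fibres of $-P_0/P_1:\mathbb P^1\to\mathbb P^1$. The blocks define an intermediate covering. By Lüroth's theorem, they are fibres of a rational function $A_0/A_1$ of degree $b$. Hence $\Pi=\langle A_0,A_1\rangle$ all along the line.

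It follows that $\dim\Pi=2$ generically, and hence everywhere on $A^\circ$. So $\Pi$ is a holomorphic map to a Grassmannian. Its derivative vanishes in the $a_w$-directions for every $w$, so it is constant.

Thus every element of $\mathcal L$ is a form of degree $N/b$ in two fixed polynomials $A_0,A_1$. All ratios then lie in $\mathbb C(A_0/A_1)$, contradicting Step 2.

**Step 4.** Let $\mathbb K=\mathbb C(a_2,\dots,a_h)$ and write $P=\sum_\delta a_{1\delta}P^{(\delta)}$, with $P^{(\delta)}\in\mathbb K[z]$. By Step 1, the $P^{(\delta)}$ have no common factor. They define a morphism $g:\mathbb P^1_{\mathbb K}\to\mathbb P^{m-1}_{\mathbb K}$, and the roots of $P$ form the pullback of the generic hyperplane.

By Lüroth's theorem, $g=g'\circ R$, where $R\in\mathbb K(z)$ and $g'$ is birational onto its image. The fibres of $R$ partition the roots into $G$-invariant blocks of size $\deg R$. By Lemma 5(4), the $P^{(\delta)}$ span a space of dimension at least three. So the image of $g$ is not a line, and $\deg R<N$.

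Step 3 now gives $\deg R=1$. Thus $g$ is birational onto a curve of degree $N$, and uniform position gives $G=S_N$. ∎

*Remark.* For $m=2$, formula (4) gives
$$P/z^2=a_{11}\big(z^2/\zeta^2+\zeta+4/z^2\big)+a_{12}\big(z/\zeta-2/z\big).$$
Its roots are paired by $z\mapsto-2\zeta/z$, as the symplectic form requires. This checks (4), and shows that Proposition 6 needs $r\ge2$.

## 5. Passing to the general cubic

**Proposition 7.** There is an irreducible locally closed subvariety $T\subset(\mathcal X_k)_{\overline{\mathbb Q}}$, étale over $B^\circ$, consisting of fixed points of $\Psi^k$ with distinct multipliers $\lambda_1,\dots,\lambda_N$, such that:

1. the $S_N$-cover $\widetilde T\to T$ that orders the multipliers is irreducible;
2. $\lambda_1\cdots\lambda_N=(-2)^{mk}$;
3. if $\sum c_j\,d\lambda_j/\lambda_j=0$ on $\widetilde T$, with constants $c_j$ in any extension of $\overline{\mathbb Q}$, then all $c_j$ are equal.

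*Proof.* Let $z_1,\dots,z_N$ be the roots of the generic $P$. They are nonconstant. So are their ratios: if $z_1/z_2$ were constant, the transposition $(2\,3)$ would give $z_2=z_3$. Hence for general $a$, the numbers $z_j^k$ are distinct and different from $0$ and $1$. By Lemma 4, they are exactly the multipliers of $(f_a,E_0)$.

Consider the open part of the fixed scheme of $\Psi^k$ in $\mathcal X_k$ where the multipliers are distinct and different from $0$ and $1$. Since $\mathcal X_k\to B$ is smooth and $d\Psi^k-1$ is invertible there, this scheme is étale over $B$. Let $T$ be its connected component containing the general $(f_a,E_0)$. It is smooth, hence irreducible.

By Proposition 6, the monodromy of $\widetilde T\to T$ is already $S_N$ along the family $(f_a,E_0)$. This proves (1). Since étale maps are open, we may replace $T$ by its nonempty open part over $B^\circ$.

For (2), evaluate Bai's identity $(\Psi^k)^*\omega=(-2)^{mk}\omega$ at a general point of $T$.

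For (3), suppose that $c_1\ne c_2$. Subtracting from the relation its image under $(1\,2)$ shows that $\lambda_1/\lambda_2$ is constant. Applying $(2\,3)$ gives $\lambda_2=\lambda_3$, a contradiction. ∎

Fix a number field $K_0$ over which $T$ is defined.

**Corollary 8.** Let $K$ be a number field. For $f\in B^\circ(K)$ outside a thin set, there are a number field $K'\supset KK_0$ and a point of $T(K')$ above $f$ whose multipliers have Galois group $S_N$ over $K'$. These multipliers are multiplicatively independent.

*Proof.* Regard $\widetilde T_{KK_0}$ as an irreducible $K$-scheme. It is finite étale over a dense open subset of $B_K$. Outside a thin set, its fibre over $f$ is the spectrum of a field. The fibre of $T_{KK_0}$ is then the spectrum of a subfield $K'$, and the extension has group $S_N$.

Suppose that $\prod\lambda_j^{n_j}=1$. If all $n_j$ are equal, they vanish by Proposition 7(2). Otherwise, say $n_1\ne n_2$. Dividing the relation by its image under $(1\,2)$ shows that $\lambda_1/\lambda_2$ is a root of unity. It generates an abelian extension of $K'$, so the alternating group fixes it. Applying $(2\,3\,4)$ gives $\lambda_2=\lambda_3$, a contradiction. ∎

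## 6. A uniform $p$-adic criterion

The linearization below is due to Herman and Yoccoz [HY]. We include a proof because we need a uniform radius.

**Lemma 9.** Given $C,\tau\ge1$, there is $\rho>0$ with the following property. Let
$$\Phi(v)=\Lambda v+\sum_{|\nu|\ge2}g_\nu v^\nu,\qquad g_\nu\in\mathbb C_p^N,\quad |g_\nu|\le C^{|\nu|-1}.$$
Assume that $\Lambda=\mathrm{diag}(\lambda_j)$, where the $\lambda_j$ are units in a finite extension of $\mathbb Q_p$ satisfying (2). Suppose that
$$0<|v_1|=\dots=|v_N|<\rho.$$
Then the orbit of $v$ stays in the closed polydisc $D$ of radius $|v_1|$ about $0$, and no nonzero power series converging on $D$ vanishes on this orbit.

*Proof.* Let $\mathcal G_s$ be the set of formal maps fixing $0$ whose linear part is diagonal with unit entries and whose higher coefficients satisfy $|g_\nu|s^{|\nu|-1}\le1$. It is a group under composition, since after extending scalars and rescaling the condition says that the coefficients are integral. It grows as $s$ decreases.

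Start with $\Phi_0=\Phi$ and $\rho_0=1/C$. Suppose that $\Phi_j\in\mathcal G_{\rho_j}$ has no nonlinear terms of degree at most $d=2^j$, and write $g_{i\nu}$ for its coefficients. Define
$$H_j(v)_i=v_i+\sum_{d<|\nu|\le2d}\frac{g_{i\nu}}{\lambda_i-\lambda^\nu}v^\nu,\qquad \rho_{j+1}=\rho_j\big(C(2d)^\tau\big)^{-1/d}.$$
By (2), $H_j\in\mathcal G_{\rho_{j+1}}$. The map $\Phi_{j+1}=H_j\Phi_jH_j^{-1}$ lies in the same group and has no nonlinear terms of degree at most $2d$.

Since $\sum(j+1)2^{-j}$ converges, the $\rho_j$ decrease to a limit $\rho>0$ depending only on $C$ and $\tau$. The compositions $H_j\circ\cdots\circ H_0$ converge formally to some $H\in\mathcal G_\rho$ with $H\Phi=\Lambda H$.

Both $\Phi$ and $H$ are analytic automorphisms of $D$. Moreover $|H(v)-v|\le|v|^2/\rho<|v|$, so every coordinate of $v'=H(v)$ is nonzero.

Suppose that a nonzero series $\Theta$ converging on $D$ vanishes on the orbit. Let $\theta_\nu$ be the coefficients of $\Theta\circ H^{-1}$, and put $c_\nu=\theta_\nu (v')^\nu$. The $c_\nu$ tend to zero and are not all zero. We have $\sum_\nu c_\nu(\lambda^\nu)^n=0$ for all $n\ge0$. Therefore
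$$\sum_\nu c_\nu\,\pi(\lambda^\nu)=0$$
for every polynomial $\pi$.

Only finitely many $|c_\nu|$ are maximal. Let $\nu_0$ be one such index. The $\lambda^\nu$ are distinct and lie in a compact ring of integers. Choose a ball containing $\lambda^{\nu_0}$ and no other $\lambda^\nu$ with $|c_\nu|$ maximal. By Kaplansky's theorem, choose $\pi$ at distance less than $1$ from the indicator function of this ball on the ring of integers. Then the term $\nu_0$ is strictly larger than every other term of the sum, a contradiction. ∎

We apply the lemma to $\Phi=\Psi^k$ near a point of $T$. Fix an affine neighbourhood of that point in $\mathcal X_k$, and an analytic chart on which the affine coordinates are convergent power series. Since $X_f$ is geometrically integral, a nonzero regular function on its part of this affine neighbourhood gives a nonzero convergent series on the chart. So whenever $D$ lies in the chart, a point as in Lemma 9 has dense orbit in $X_f$.

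## 7. Proofs of the theorems

### Proof of Theorem 1

Take $f$ and a periodic point as in Corollary 8. Choose $p$ and an embedding $\overline{\mathbb Q}\subset\mathbb C_p$ for which the multipliers are units. Yu's estimate gives (2).

Choose a chart in which $d\Psi^k$ is diagonal. After increasing $C$, Lemma 9 applies. It gives a nonempty open subset of $X_f(\mathbb C_p)$ consisting of points with dense orbit. This subset contains an algebraic point $x$, since algebraic points are dense in $X_f(\mathbb C_p)$. The whole orbit of $x$ is defined over the number field $K(x)$. ∎

### Proof of Theorem 2

**Step 1: choice of the prime.** Take $t_0\in T(K')$ as in Corollary 8. By Chebotarev's theorem, there is a prime of $K'$ with completion $\mathbb Q_p$, with $p$ odd, at which the splitting field is unramified, the multipliers are units, and Frobenius permutes them in an $N$-cycle.

Let $\mathbb E/\mathbb Q_p$ be the unramified extension of degree $N$, with Frobenius $\varphi$. On a small ball around $t_0$ in $T(\mathbb Q_p)$, the multipliers are analytic functions
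$$\lambda_j(t)=\varphi^j(\lambda_0(t))\in\mathcal O_{\mathbb E}^\times\qquad(j\in\mathbb Z/N).$$
Put $\alpha_j=\log_p\lambda_j$.

**Step 2: estimate (2) holds uniformly on an open set.** We have
$$\det(\alpha_{i+j})_{i,j}=\pm\prod_{\eta^N=1}\ \sum_j\eta^j\alpha_j.$$
The factor with $\eta=1$ is $mk\log_p(-2)\ne0$, by Proposition 7(2). Every other factor has nonzero differential as a power series, by Proposition 7(3) and the irreducibility of $\widetilde T$. So the determinant is a nonzero power series. Choose a smaller compact ball $\mathcal U\subset T(\mathbb Q_p)$ on which it does not vanish.

Since $p$ is odd and $\mathbb E$ is unramified, $|x-1|\ge|\log_px|$ for all $x\in\mathcal O_{\mathbb E}^\times$. Also, $\varphi$ is an isometry commuting with $\log_p$. For $0\ne n\in\mathbb Z^N$ we therefore have, on $\mathcal U$,
$$|\lambda^n-1|\ \ge\ \Big|\sum_jn_j\alpha_j\Big|\ =\ \max_i\Big|\sum_jn_j\alpha_{i+j}\Big|\ \ge\ c\max_j|n_j|_p\ \ge\ \frac{c}{\|n\|}.$$
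Here $c>0$ is independent of the point of $\mathcal U$, because the inverse of $(\alpha_{i+j})$ is bounded there.

**Step 3: an open set of dense orbits.** Recall that $T\to B$ is étale and $\mathcal X_k\to B$ is smooth. Near a point of $\mathcal U$, we can thus choose analytic coordinates $(f,u)$ on $\mathcal X(\mathbb Q_p)$, with $u\in\mathbb Q_p^N$, in which $T=\{u=0\}$.

Choose a left eigenvector of $d\Psi^k$ for $\lambda_0$, with entries in $\mathbb E$, depending continuously on $f$. Let $Q_f$ be the matrix whose rows are its $N$ Frobenius conjugates. These rows are eigenvectors for distinct eigenvalues, so $Q_f$ is invertible. The coordinates $v=Q_fu$ diagonalize $d\Psi^k$.

Restrict $f$ to a small compact ball. Then $Q_f^{\pm1}$ are bounded, and $\Psi^k$ is given by convergent series in $(f,u)$. Together with Step 2, this shows that Lemma 9 applies with $\tau=1$ and a single constant $C$.

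For $0\ne u\in\mathbb Q_p^N$, the coordinates of $v=Q_fu$ are Frobenius conjugates of each other. They therefore have the same nonzero absolute value. Consequently, for every $f$ in the ball and every nonzero $u$ in a fixed small neighbourhood of $0$, the point $(f,u)$ has dense orbit.

**Step 4: rational points.** By Step 3, the set
$$\{(f,E)\in\mathcal X(\mathbb Q_p): f\in B^\circ,\ E\text{ has dense orbit in }X_f\}$$
has nonempty interior. It is invariant under $\mathrm{GL}(V\otimes\mathbb Q_p)$ and under scaling $f$. So it has an interior point $(f_1,E_*)$, where $f_1$ has coefficients in $\mathbb Z_p$.

Vanishing on $E_*$ just means that certain coefficients are zero. Take a sufficiently large power $q$ of $p$, and an integral cubic $f_*\equiv f_1\pmod q$ vanishing on $E_*$. Every $f$ as in the theorem then lies in $B^\circ$, and $E_*$ has dense orbit in $X_f$. Since $\Psi$ is defined over $\mathbb Q$, this orbit lies in $X_f(\mathbb Q)$. ∎
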